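\documentclass{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defn}[theo]{Definition}
\newtheorem{eg}[theo]{Example}
\newtheorem{rmk}[theo]{Remark}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calF}{{\mathcal F}}
\newcommand{\calK}{{\mathcal K}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\calD}{{\mathcal D}}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\delbar}{{\bar\partial}}
\newcommand{\mr}{\mathrm}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
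\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Pois}{Pois}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title{Poisson Centres and Deformations of the\\ Feigin--Odesskii Brackets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We determine the Poisson deformations of the elliptic brackets $q_{n,k}$ of Feigin and Odesskii on $\PP^{n-1}$. For every coprime pair with $1\leq k\leq n-2$ and every elliptic curve, the second Poisson cohomology is two dimensional, and every nearby Poisson structure is again a Feigin--Odesskii bracket. Each family is therefore dense in an irreducible component, of dimension $n^2+1$, of the space of Poisson structures. We deduce the analogous statement for families of quadratic algebras quantizing these brackets. The proof treats the bracket as a boundary condition for the moduli of vector bundles on the curve, and computes the functions on its Poisson centre there.
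\end{abstract}

\tableofcontents

\section{Introduction}

The elliptic algebras $Q_{n,k}$ were introduced by Feigin and Odesskii \cite{FO89} as generalizations of the Sklyanin algebra, and are central examples of noncommutative projective spaces. Their classical counterparts are Poisson structures $q_{n,k}$ on $\PP^{n-1}$, which Feigin--Odesskii \cite{FO98} and Polishchuk \cite{Pol} described in terms of vector bundles on an elliptic curve. A basic problem in the classification of Poisson structures on projective space (see \cite{PymSurvey} \cite{PS}) is to decide whether these families are complete: is every small deformation of $q_{n,k}$ obtained by varying the curve, the scale and the coordinates? For $n=3$ this is elementary, and for $n=4$ it follows from the classification of Poisson structures on $\PP^3$ \cite{CL} \cite{LPT}. Pym \cite{Pym} treated $q_{5,1}$, and Pym and Schedler \cite{PS} treated $q_{n,1}$ for all odd $n$. The toric degenerations of \cite{MPS} \cite{Mat} reach the brackets with $\gcd(n,k+1)=1$. All of these higher dimensional results require an open symplectic leaf, so none of them applies when $n\geq 6$ is even.

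In this paper, we solve the problem for all $(n,k)$ and all elliptic curves. The method comes from the work of Butson and Yoo \cite{BY} on degenerate field theories. They regard a Poisson structure as a boundary condition for a non-degenerate \emph{bulk}, and identify the universal bulk with the \emph{Poisson centre}, a twisted cotangent bundle whose functions form the Poisson complex. This construction has since been used to study quantization \cite{GWB} \cite{Zeng}. Here we use it to compute deformations. The Feigin--Odesskii brackets come with a natural bulk, the moduli of vector bundles on the curve, and the geometry of that space controls the Poisson complex even where the bracket is very singular.

\subsection{Summary of Results}

We first describe the argument in terms of shifted symplectic geometry. This is only motivation, and the proofs use ordinary varieties.

Let $C$ be an elliptic curve and $V$ a stable bundle on $C$ of rank $k$ and degree $n$. The bracket $\pi=q_{n,k}$ lives on the projective space $X=\PP\Ext^1(V,\calO)$ of extensions
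$$0\to\calO\to E\to V\to 0.$$
Taking the middle term defines a Lagrangian map from $X$ to the $1$-shifted symplectic stack $Y$ of bundles with determinant $\det V$, taken modulo scalar automorphisms. The universal property of the Poisson centre $T^*_\pi[1]X$ gives a map $T^*_\pi[1]X\to Y$, which exhibits the centre as the formal completion of $Y$ along $X$. The Poisson complex of $X$ is thus the de Rham complex of $X$ relative to $Y$.

This has two consequences. First, an unstable bundle has a one-parameter group of automorphisms whose weights on the directions normal to its stratum all have the same sign. It follows that unstable bundles contribute nothing to the cohomology. Let $X^{ss}\subset X$ be the open set where $E$ is semistable.

\begin{theo}\label{A}
The restriction map $H^\bullet_\pi(X)\to H^\bullet_\pi(X^{ss})$ on Poisson cohomology is an isomorphism. If $\gcd(n,k+1)=1$, then $H^\bullet_\pi(X)$ is the singular cohomology of the open symplectic leaf, and $\pi$ is holonomic in the sense of \cite{PS}.
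\end{theo}

Second, the fibre of $X\to Y$ over $E$ is an open subset of a different projective space, namely $\PP H^0(E)$. For general $E$, its complement contains a single irreducible hypersurface, which is birational to $C\times\PP^{n-3}$. Taking residues along this hypersurface turns a Poisson deformation into a function of $E$ with values in $H^1(C,\C)$. The moduli space of semistable bundles is compact, so this function is constant. This leads to the main result. Let $\Pois_n\subset H^0(\PP^{n-1},\wedge^2T)$ be the scheme defined by the equation $[\pi,\pi]=0$.

\begin{theo}\label{B}
Let $\gcd(n,k)=1$ and $1\leq k\leq n-2$, and let $\pi$ be a Feigin--Odesskii bracket of type $(n,k)$, attached to any elliptic curve $C$.
\begin{enumerate}
\item $H^1_\pi(X)=0$, and residues define an isomorphism $H^2_\pi(X)\cong H^1(C,\C)$.
\item $\Pois_n$ is smooth of dimension $n^2+1$ at $\pi$, and every Poisson structure sufficiently close to $\pi$ is a Feigin--Odesskii bracket of type $(n,k)$.
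\end{enumerate}
In particular, the brackets of type $(n,k)$ are Zariski dense in an irreducible component of $\Pois_n$.
\end{theo}

In the remaining case $k=n-1$ the bracket is zero. Finally, let $\calA_n$ be the variety of quadratic algebras on $n$ generators which have the same dimensions as the polynomial ring in degrees $2$ and $3$.

\begin{theo}\label{Q}
Take a family in $\calA_n$ which quantizes the brackets of type $(n,k)$, in the sense of Definition \ref{family}. Then its members, written in all bases of generators, are Zariski dense in an irreducible component of $\calA_n$ of dimension $n^2+1$.
\end{theo}

The application to the algebras $Q_{n,k}$ is explained in Remark \ref{elliptic}.

The closest earlier work is that of Pym and Schedler \cite{PS}. For $q_{n,1}$ with $n$ odd, they compare the second Poisson cohomology with the cohomology of the open leaf, using local normal forms in low codimension, and they apply the result to the elliptic algebras. Our argument needs neither normal forms nor an open leaf. To our knowledge, the completeness in Theorem \ref{B} was open whenever $n>4$ and $\gcd(n,k+1)>1$. The vanishing of $H^1_\pi$ is due to Hua and Polishchuk \cite{HPbos}, and is recovered here along the way.

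\subsection{Acknowledgements}

Several ideas used below come from other authors. The relation between Lagrangians and Poisson centres, which we take from \cite[\S 3.1]{BY}, is attributed there to Costello and Rozenblyum, and is developed by Melani and Safronov \cite{MS}. The shifted Lagrangian origin of the Feigin--Odesskii brackets is due to Hua--Polishchuk \cite{HP18} and Safronov \cite{Saf}, and the description of their leaves goes back to \cite{FO98}. Section \ref{boundary} gives a direct proof of the part of this picture that we need. The weight argument of Section \ref{local} is modelled on Teleman's proof that quantization commutes with reduction \cite{Tel}.

\subsection{Conventions}

\begin{itemize}
\item We work over $\C$. The curve $C$ carries a nonzero holomorphic $1$-form $\omega$, which fixes Serre duality. For a $(0,1)$-form $x$ we write $\int x=\int_Cx\wedge\omega$. Projective spaces parametrize lines.
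\item The \emph{class} of a coherent sheaf on $C$ is the pair (rank, degree), its slope is $\mu$, and $\chi((\rho,d),(\rho',d'))=\rho d'-\rho'd$. The standard facts (A1)--(A4) about such sheaves are stated in Appendix \ref{app}.
\item $V$ is stable of class $v=(k,n)$, where $\gcd(n,k)=1$ and $1\leq k\leq n-2$. We put $r=\gcd(n,k+1)$ and $m=n/r$. Since $r\leq k+1<n$, we have $m\geq2$.
\item $E$ always denotes a bundle of class $(k+1,n)$ with $\det E\cong\det V$.
\item For a smooth Poisson variety $U$, $H^\bullet_\pi(U)$ is the Zariski hypercohomology of $(\wedge^\bullet T_U,d_\pi)$, the complex of the cotangent Lie algebroid. On projective space it is computed by global polyvector fields, by Bott vanishing. The isotropy Lie algebra at $x$ is $\g_x=\ker\pi^\sharp_x\subset T^*_xU$.
\item Singular cohomology has complex coefficients.
\end{itemize}

\section{Feigin--Odesskii Brackets as Boundary Conditions}\label{boundary}

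In this section, we describe the bracket through the fibres of the map to the moduli of bundles, and identify the Poisson differential with the de Rham differential of these fibres.

\subsection{Spaces of Extensions and Spaces of Sections}

\begin{defn}
Let $P_E=\PP H^0(E)$. For $[s]\in P_E$, let $Q_s$ be the cokernel of $s:\calO\to E$, a coherent sheaf of class $v$. The \emph{fibre over $E$} is the open subset $F_E\subset P_E$ on which $Q_s$ is stable.
\end{defn}

If $[s]\in F_E$, then $Q_s\cong V$ by (A2). We thus have an exact sequence
\begin{equation}\label{ext}
0\to\calO\xrightarrow{s}E\xrightarrow{p}V\to0,
\end{equation}
with $p$ unique up to scale. From now on we exclude the bundle $E=\calO\oplus V$. The class $\xi$ of \eqref{ext} is then nonzero, and we obtain a morphism $g:F_E\to X$. As $E$ varies, the images of these morphisms partition $X$.

By Serre duality $\Ext^1(V,\calO)^*=H^0(V)$, and the cohomology sequence of \eqref{ext} gives an isomorphism
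\begin{equation}\label{lag}
T_{[s]}F_E=H^0(E)/\C s\xrightarrow{\ p\ }\xi^\perp=T^*_{[\xi]}X.
\end{equation}
It is unchanged when $s$ or $p$ is rescaled. This isomorphism is the concrete form of the Lagrangian condition.

\begin{defn}
The \emph{Feigin--Odesskii bracket} is the tensor $\pi$ on $X$ for which $\pi^\sharp:T^*X\to TX$ is the inverse of \eqref{lag} followed by $dg$. A \emph{bracket of type $(n,k)$} on $\PP^{n-1}$ is a nonzero multiple of such a tensor, for some $C$ and $V$, transported by an isomorphism $X\cong\PP^{n-1}$.
\end{defn}

Formula \eqref{massey} below expresses $\pi$ as a triple Massey product. This is the usual formula for the bracket of \cite{FO98} \cite{Pol}, up to normalization; see \cite{HP23}.

\subsection{The Poisson Centre as a Relative de Rham Complex}

For a local function $f$ on $X$, let $\zeta_f$ be the vector field on $F_E$ which corresponds to $df$ under \eqref{lag}.

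\begin{prop}\label{action}
The tensor $\pi$ is a Poisson bivector, and $[\zeta_f,\zeta_{f'}]=\zeta_{\{f,f'\}}$.
\end{prop}

\begin{proof}
Choose a linear space $N\subset\Omega^{0,1}(V^\vee)$ of representatives for $\Ext^1(V,\calO)$. Since $V$ is simple, we can define $J:\Omega^{0,1}(\End V)\to\Omega^0(\End V)$ by
$$J(\bar\omega\,\mr{id})=0,\qquad J(\delbar\phi)=\phi\quad\text{whenever }\textstyle\int\tr(\phi)\bar\omega=0.$$
Define $J$ on scalar forms in the same way. By Stokes' theorem, $\int\tr(J(x)y)$ is skew in $x$ and $y$. For $\xi\in N$ and $a,a'\in H^0(V)$, put $w(a)=J(a\xi)+J(\xi a)\,\mr{id}$ and
\begin{equation}\label{massey}
\hat\pi_\xi(a,a')=\int\xi\,w(a)\,a'=\int\tr\big(J(a\xi)\,a'\xi\big)+\int J(\xi a)\,\xi a'.
\end{equation}
This is a quadratic bivector field on $N$. By skewness, its derivative in the direction $\eta\in N$ is
\begin{equation}\label{deriv}
(\partial_\eta\hat\pi)_\xi(a,a')=\int\eta\,\big(w(a)a'-w(a')a\big).
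\end{equation}

Let $\hat F$ be the space of pairs $(s,p)$ as in \eqref{ext}. Since $H^0(V^\vee)=0$, each pair has a unique smooth splitting $\Phi:\calO\oplus V\to E$ such that
$$\Phi^{-1}\delbar_E\Phi=\delbar+\begin{pmatrix}0&\xi\\0&0\end{pmatrix}\qquad\text{with }\xi\in N,$$
and $\Phi$ depends holomorphically on $(s,p)$. Consider the matrix of $1$-forms on $\hat F$
$$u=\Phi^{-1}d\Phi=\begin{pmatrix}u_0&b\\a&u_1\end{pmatrix}.$$
Here $a=p(ds)$ is the map \eqref{lag}. Differentiating the equation defining $\xi$ along a tangent vector gives
\begin{equation}\label{eom}
\delbar a=0,\qquad\delbar u_0=-\xi a,\qquad\delbar u_1=a\xi,\qquad d\xi=\delbar b+\xi(u_1-u_0).
\end{equation}
Hence $u_1-u_0=w(a)+\sigma$ for a scalar $1$-form $\sigma$ on $\hat F$. Pairing the last equation with $H^0(V)$, we find $d\xi=\hat\pi^\sharp(a)+\sigma\xi$. Thus $\pi$ is the bivector induced by $\hat\pi$.

Regard $f$ and $f'$ as homogeneous functions of degree zero on $N$. The vector field which rescales $p$ has $a=0$ and $\sigma\neq0$. We can therefore lift $\zeta_f,\zeta_{f'}$ to local vector fields $\zeta,\zeta'$ on $\hat F$ annihilated by $\sigma$. Then $a(\zeta)=df$ and $\zeta(\xi)=\hat\pi^\sharp df$, and similarly for $\zeta'$. The lower left entry of the Maurer--Cartan equation $du(\zeta,\zeta')=-[u(\zeta),u(\zeta')]$ reads
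$$da(\zeta,\zeta')=-\big(w(df)\,df'-w(df')\,df\big).$$
Using \eqref{deriv}, we obtain for each $\eta\in N$
\begin{align*}
\langle a([\zeta,\zeta']),\eta\rangle&=\langle\zeta(df')-\zeta'(df)-da(\zeta,\zeta'),\eta\rangle\\
&=\hat\pi(df,\partial_\eta df')+\hat\pi(\partial_\eta df,df')+(\partial_\eta\hat\pi)(df,df')=\partial_\eta\{f,f'\}.
\end{align*}
This is the stated commutation relation. Applying $dg$ to it gives the Jacobi identity.
\end{proof}

\begin{cor}\label{chain}
Under the isomorphism $g^*\wedge^\bullet T_X\cong\Omega^\bullet_{F_E}$ dual to \eqref{lag}, pullback intertwines $d_\pi$ with the de Rham differential.
\end{cor}

\begin{proof}
Evaluate Cartan's formula for $d_\pi$ on the forms $df_i$, and Cartan's formula for $d$ on the vector fields $\zeta_{f_i}$. The results agree by Proposition \ref{action}.
\end{proof}

\begin{cor}\label{leaves}
The nonempty sets $g(F_E)$ are the symplectic leaves of $X$, and $F_E\to g(F_E)$ is a torsor for $\Aut(E)/\C^*$. For $x=g([s])$, the map $\phi\mapsto p(\phi s)$ identifies $\End(E)/\C$ with $\g_x$, up to the sign of the bracket.
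\end{cor}

\begin{proof}
Two points of $F_E$ have the same image exactly when an automorphism of $E$ relates them. An automorphism fixing $[s]$ acts by scalars on $\calO$ and on $V$. These scalars agree since $\xi\neq0$, and the automorphism is then scalar since $\Hom(V,\calO)=0$.

A vector in $\ker dg$ has a lift to $\hat F$ with $d\xi=0$. For this lift, \eqref{eom} says that $u$ is a holomorphic endomorphism of $E$. Thus $\ker dg=\End(E)/\C$. The image of $dg$ is the image of $\pi^\sharp$, and $F_E$ is connected, so $g(F_E)$ is an open subset of a leaf. These sets partition $X$, so they are the leaves.

The fields $\zeta_f$ with $df_x\in\g_x$ restrict to the invariant vector fields on the torsor $g^{-1}(x)$. The last statement now follows from Proposition \ref{action}.
\end{proof}

\section{Localization to Semistable Bundles}\label{local}

In this section, we give a criterion for a Poisson subvariety to be invisible to Poisson cohomology, and use it to prove Theorem \ref{A}. We then assemble the fibres over the semistable bundles into a single family.

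\subsection{A Vanishing Criterion for Poisson Subvarieties}

\begin{prop}\label{weights}
Let $Z$ be a smooth, connected, closed Poisson subvariety of a smooth Poisson variety $U$. Suppose that Zariski locally there is a $1$-form $\theta$ such that, at each point $x\in Z$, we have $\theta_x\in\g_x$, and the eigenvalues of $\ad\theta_x$ on $\g_x$ are real, non-positive and not all zero. Then $H^\bullet_\pi(U)\to H^\bullet_\pi(U\setminus Z)$ is an isomorphism.
\end{prop}

\begin{proof}
Let $\nu$ be the normal bundle of $Z$ and $c$ its rank. The local cohomology of the Poisson complex along $Z$ is the complex $\calH^c_Z(\calO_U)\otimes\wedge^\bullet T_U[-c]$, and it suffices to show that this is locally acyclic. Filter $\calH^c_Z(\calO_U)$ by the annihilators of the powers of the ideal of $Z$. This filtration is exhaustive and is preserved by Hamiltonian vector fields. The associated graded complexes are
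\begin{equation}\label{graded}
\det\nu\otimes\Sym^j\nu\otimes\wedge^\bullet T_U|_Z,\qquad j\geq0.
\end{equation}

Consider the Lie derivative $L_\theta=d_\pi\iota_\theta+\iota_\theta d_\pi$ of the cotangent algebroid. The vector field $\pi^\sharp\theta$ vanishes along $Z$, so $L_\theta$ is $\calO_Z$-linear on \eqref{graded}. At $x\in Z$, it is induced by the endomorphism
$$\alpha\mapsto[\theta,\alpha]=L_{\pi^\sharp\theta}\,\alpha-\iota_{\pi^\sharp\alpha}\,d\theta$$
of $T^*_xU$, and by its restriction to $\nu_x^*\subset\g_x$.

On $\g_x$ this endomorphism is $\ad\theta_x$. On $T_x^*U/\g_x$ it is zero, because $\pi^\sharp\alpha$ is tangent to $Z$, so that $\pi^\sharp[\theta,\alpha]=[\pi^\sharp\theta,\pi^\sharp\alpha]$ vanishes along $Z$. Moreover, for $\alpha\in\g_x$ the covector $[\theta,\alpha]$ is the composite of $\alpha$ with the linearization of $\pi^\sharp\theta$, which kills $T_xZ$. Thus $\ad\theta_x$ maps $\g_x$ into $\nu^*_x$, and has the same trace on these two spaces.

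It follows that the eigenvalues of $L_\theta$ are non-negative on $T_xU$ and on $\nu_x$, and that its eigenvalue on $\det\nu_x$ is positive. Hence $L_\theta$ is invertible on \eqref{graded}, and $L_\theta^{-1}\iota_\theta$ is an $\calO_Z$-linear contracting homotopy.
\end{proof}

\subsection{The Unstable Locus}

\begin{proof}[Proof of Theorem \ref{A}]
Put $Z_0=X\setminus X^{ss}$. Given $Z_i$, let $Z_{i+1}$ be the union of its singular locus and the locus where the Harder--Narasimhan type of $E$ is not locally constant on $Z_i$. This subset is closed and nowhere dense in $Z_i$. By Corollary \ref{leaves}, Hamiltonian flows preserve the isomorphism class of $E$, so they preserve each $Z_i$. It suffices to apply Proposition \ref{weights} successively to the components $Z$ of the sets $Z_i\setminus Z_{i+1}$.

The universal middle term has a relative Harder--Narasimhan filtration over $Z$, by (A4). It splits over affine open subsets of $Z$, since the relevant groups $\Ext^1$ vanish on every fibre by (A1). Write the splitting as $\bigoplus E_j$, with slopes decreasing in $j$, and let $\phi$ act on $E_j$ by the scalar $j$. At each point of $Z$ we have $\Hom(E_j,E_l)=0$ for $j<l$ and $\Hom(E_j,E_l)\neq0$ for $j>l$. Hence the eigenvalues of $\ad\phi$ on $\End(E)/\C$ are non-positive and not all zero. By Corollary \ref{leaves}, a local extension of $\pm p(\phi s)$ to a $1$-form on $X$ has the required properties. This proves the first statement.

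If $r=1$, there is exactly one semistable $E$, and it is stable. Then $X^{ss}$ is an open leaf, and its Poisson complex is its algebraic de Rham complex, which computes singular cohomology.

Holonomicity means that the complex $M=\wedge^\bullet T_X\otimes_\calO\calD_X$ of right $\calD_X$-modules has holonomic cohomology. The filtrations and homotopies above are $\calO$-linear, so they persist after tensoring with the locally free module $\calD_X$. Therefore $M$ is the derived direct image of its restriction to $X^{ss}$. That restriction is a shifted Spencer resolution of the canonical bundle, and direct images preserve holonomicity.
\end{proof}

\subsection{A Global Model for the Bulk}\label{atlas}

A semistable $E$ has slope greater than $1$, so it is globally generated, with $h^0(E)=n$ and $h^1(E)=0$. Let $S$ be the variety of semistable bundles $E$ equipped with an isomorphism $P_E\cong\PP^{n-1}$. It is a smooth subvariety of a Quot scheme of $\calO^n$, of dimension $n^2-1$, and $G=\mr{PGL}_n$ acts on it. The stack $[S/\mr{GL}_n]$ has good moduli space $\PP^{r-1}$, by (A3). Hence $S$ is irreducible, and
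\begin{equation}\label{vanish}
H^i(S,\calO_S)^G=H^i(\PP^{r-1},\calO)=0\qquad\text{for }i>0.
\end{equation}

The fibres $F_E$ form an open subset $\calF\subset S\times\PP^{n-1}$. Since a pair $(E,[s])$ with $[s]\in F_E$ has only scalar automorphisms, the map $g:\calF\to X^{ss}$ is the $G$-torsor of projective frames of $H^0(E)$. By Corollary \ref{chain}, the Poisson complex of $X^{ss}$ is $(g_*\Omega^\bullet_{\calF/S})^G$. The map $g$ is affine and $G$ is reductive, so Theorem \ref{A} gives
\begin{equation}\label{bulk}
H^\bullet_\pi(X)=\HH^\bullet(\calF,\Omega^\bullet_{\calF/S})^G.
\end{equation}

\begin{defn}
For semistable $E$, let $\ell(E)$ be the largest dimension of $\Hom(E,E_0)$, where $E_0$ ranges over the stable bundles of slope $\mu(E)$. We call $E$ \emph{regular} if $\ell(E)=1$, and \emph{generic} if it is a sum of $r$ pairwise non-isomorphic stable bundles.
\end{defn}

By (A3), generic bundles are regular and form a dense open subset of $S$, and a regular bundle has $\dim\End(E)=r$.

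\begin{prop}\label{codim}
The locus $\ell(E)\geq j$ has codimension at least $j^2-1$ in $S$.
\end{prop}

\begin{proof}
Under (A3), suppose that $E$ corresponds to a torsion sheaf supported at $t$ points, with $\ell_i$ cyclic summands at the $i$-th point. Then $\ell(E)=\max\ell_i$ and $\dim\End(E)\geq\sum\ell_i^2$. There are finitely many choices for the lengths of the summands. For each choice, the bundles with the given determinant depend on $t-1$ parameters, and each has an orbit of dimension $n^2-\dim\End(E)$. They therefore form a locus of codimension $\dim\End(E)-t\geq\sum(\ell_i^2-1)$.
\end{proof}

\section{The Topology of the Fibres}

In this section, we compute $H^1(F_E)$ and $H^2(F_E)$. The roles of the two bundles in \eqref{ext} are now exchanged: we fix a semistable $E$, and stratify $P_E$ by the instability of the cokernel.

\subsection{Stratification by the Cokernel}

Let $B\subset P_E$ be the closed set of sections killed by some nonzero map $\psi:E\to E_0$, with $E_0$ stable of slope $\mu(E)$. Only finitely many $E_0$ occur. Each such $\psi$ is surjective with semistable kernel of the same slope, so it is surjective on global sections. Since $h^0(E_0)=m$, we have
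\begin{equation}\label{bad}
\mr{codim}\,B\geq m-\ell(E)+1.
\end{equation}
Put $P^\circ=P_E\setminus B$. For $[s]\in P^\circ$, every Harder--Narasimhan slope of $Q_s$ is strictly greater than $\mu(E)$. Indeed, $Q_s$ is a quotient of $E$, and it has no stable quotient of slope $\mu(E)$.

\begin{prop}\label{smooth}
The map $[s]\mapsto Q_s$, from $P^\circ$ to the stack of sheaves of class $v$ and determinant $\det V$, is smooth. In particular, $F_E$ is nonempty if $\ell(E)\leq2$.
\end{prop}

\begin{proof}
Write $Q=Q_s$. By (A1) we have $\Ext^1(E,Q)=0$, so the connecting map $H^0(Q)\to\Ext^1(Q,Q)$ is surjective. The Kodaira--Spencer map is its restriction to the hyperplane $H^0(E)/\C s$, and thus has image of codimension at most one. The image lies in the traceless hyperplane, because the determinant is constant, so it equals that hyperplane. This proves smoothness.

If $\ell(E)\leq2$, then $P^\circ\neq\emptyset$ by \eqref{bad}. The unstable strata have positive codimension by (A4), so $F_E$ is dense in $P^\circ$.
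\end{proof}

We now list the strata of small codimension, using (A4). A type with three or more steps has codimension at least $3$. A type $(w,v-w)$ has codimension $\chi(v,w)$, where the rank of $w$ lies in $[0,k)$. Since $\gcd(n,k)=1$, the codimension determines $w$. Let $(v_1,v_2)$ be the type of codimension one. Then $\chi(v_2,v_1)=1$, so $v_1,v_2$ is a basis of $\Z^2$. The type of codimension two is
$$\text{(I)}\quad(v_1-v_2,\ 2v_2)\quad\text{if }2\,\mr{rk}\,v_1\geq k,\qquad\qquad\text{(II)}\quad(2v_1,\ v_2-v_1)\quad\text{otherwise.}$$

\begin{defn}
Let $D^\circ\subset P^\circ$ be the locus where $Q_s=V_1\oplus V_2$, with $V_i$ stable of class $v_i$. Let $D$ be its closure in $P_E$, and define $\delta:D^\circ\to\Pic^{\deg v_2}(C)\cong C$ by $\delta([s])=\det V_2$.

Let $\Sigma^\circ\subset P^\circ$ be the open part of the codimension two stratum where $Q_s=A\oplus A'\oplus A''$ is a sum of three pairwise non-isomorphic stable sheaves. We write $A,A'$ for the two summands of the same class.
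\end{defn}

By Proposition \ref{smooth}, $D^\circ$ is a smooth divisor in the open set $P^{(1)}=F_E\cup D^\circ$. The set $P^{(2)}=P^{(1)}\cup\Sigma^\circ$ is open as well, and its complement in $P^\circ$ has codimension at least $3$.

\subsection{The Boundary Divisor}

We parametrize these strata by towers of projective bundles. Let $w_1,\dots,w_j$ be primitive classes of sheaves, of slope greater than $\mu(E)$. By (A1) and (A2), the tuples $(W_i,[\psi_i])$, with $W_i$ stable of class $w_i$ and $[\psi_i]\in\PP\Hom(E,W_i)$, form a product of projective bundles over $C$. Restrict to the open subset on which
\begin{equation}\label{surj}
(\psi_i):H^0(E)\to\textstyle\bigoplus_iH^0(W_i)\quad\text{is surjective},
\end{equation}
and let $I(w_1,\dots,w_j)$ be the projective bundle of lines $[s]$ in the kernel. This variety is irreducible or empty, and it maps to $P_E$.

\begin{prop}\label{lift}
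Suppose that $[s]\in P^\circ$ and $Q_s=W_0\oplus W_1\oplus\dots\oplus W_j$ with all summands stable. Then the projections $\psi_i:E\to W_i$, for $1\leq i\leq j$, satisfy \eqref{surj}.
\end{prop}

\begin{proof}
The kernel $E'$ of the surjection $(\psi_i)$ is an extension of $W_0$ by $\calO$. It does not split, since $\mu(W_0)>\mu(E)$ gives $\Hom(W_0,E)=0$. As also $\Hom(W_0,\calO)=0$, we get $H^1(E')=\Hom(E',\calO)^*=0$.
\end{proof}

\begin{prop}\label{divisor}
Let $E$ be regular. Then $D^\circ$ is nonempty and irreducible. It is birational over $C$ to $C\times\PP^{n-3}$, and $\delta$ is surjective on fundamental groups.
\end{prop}

\begin{proof}
By Corollary \ref{leaves}, $\pi$ pulls back to a $2$-form of rank $n-r>0$ on the nonempty set $F_E$. Projective space has no nonzero holomorphic $2$-form, so $P_E\setminus F_E$ contains a divisor. The complement of $P^{(1)}$ has codimension at least $2$, by \eqref{bad}. Hence $D^\circ\neq\emptyset$, and in particular $\mu(v_2)>\mu(E)$.

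A stable sheaf of class $v$ has no nonzero map to a stable sheaf of class $v_2$. The only such map from $V_1\oplus V_2$ is the projection to $V_2$, up to isomorphism. By Proposition \ref{lift}, the preimage of $P^{(1)}$ in $I(v_2)$ therefore maps bijectively to $D^\circ$, and so isomorphically, since $D^\circ$ is smooth. Thus $D^\circ$ is obtained from $C$ by forming projective bundles and passing to dense open subsets. The claims follow.
\end{proof}

\begin{prop}\label{branches}
Let $E$ be generic. Over each prime divisor of $D$ there is exactly one prime divisor of the normalization of $D$.
\end{prop}

\begin{proof}
This is clear for a divisor which meets $D^\circ$. Any other prime divisor of $D$ either has its generic point in $\Sigma^\circ$ or is a component of $B$.

\emph{The normalization along $\Sigma^\circ$.} Let $\tilde D\to P^{(2)}$ be the relative Quot scheme of quotients of $Q_s$ of class $v_2$. It is proper over $P^{(2)}$, and it is smooth of pure dimension $n-2$ by (A4) and Proposition \ref{smooth}. Comparing slopes, we see that its fibres are empty over $F_E$ and are single points over $D^\circ$. Over $\Sigma^\circ$ they have two points, given by the quotients $A,A'$ in case (I) and by the subsheaves $A,A'$ in case (II). Hence $\tilde D$ is the normalization of $D\cap P^{(2)}$.

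Assuming $\Sigma^\circ\neq\emptyset$, it therefore suffices to prove that
$$\tilde\Sigma=\{([s],L)\in\Sigma^\circ\times\Pic(C)\ :\ L\cong\det A\text{ or }L\cong\det A'\}$$
is irreducible. Take $(w_1,w_2)=(v_2,v_2)$ in case (I), and $(w_1,w_2)=(v_1,v_2-v_1)$ in case (II). Let $I^\circ\subset I(w_1,w_2)$ be the preimage of $P^{(2)}$, which is open.

At a point of $I^\circ$, both maps $\psi_i$ descend to $Q_s$, and \eqref{surj} prevents $\psi_1$ from factoring through $\psi_2$. The point cannot lie over $F_E$, where $\psi_2$ would vanish. Nor can it lie over $D^\circ$: there $\psi_2$ would vanish in case (II), and both maps would be the projection to $V_2$ in case (I). So the point lies over $\Sigma^\circ$, and $\psi_2$ is the projection to a summand of least slope. The map $\psi_1$ is then nonzero on one of the other two summands. These have slope at least $\mu(w_1)$, so $W_1$ is isomorphic to $A$ or $A'$.

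We obtain a morphism $I^\circ\to\tilde\Sigma$, given by $([s],\det W_1)$. It is surjective by Proposition \ref{lift}, so $\tilde\Sigma$ is irreducible.

\emph{The components of $B$.} Write $E=\bigoplus E_i$. The components of $B$ are the linear subspaces $B_i=\{s_i=0\}$, of codimension $m$. We need only consider the case $m=2$ and $B_i\subset D$. The hypersurface $D$ is invariant under the torus $\Aut(E)$, so $D\cap P^\circ$ is the preimage of an irreducible hypersurface $\bar D\subset\prod_j\PP H^0(E_j)$.

Blow up $B_i$ and remove the other $B_j$. The resulting variety and its exceptional divisor are both smooth over $\prod_j\PP H^0(E_j)$, with irreducible fibres. The strict transform of $D$ is the preimage of $\bar D$. It thus meets the exceptional divisor in a single prime divisor, and it is smooth at the generic point of that divisor. This is the only point over the generic point of $B_i$. Over a neighbourhood of the latter point, the strict transform is therefore the normalization of $D$, and the claim follows.
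\end{proof}

\subsection{Cohomology in Low Degrees}

\begin{prop}\label{fibre}
If $E$ is regular, then $H^1(F_E)=0$. If $E$ is generic, then $\Res:H^2(F_E)\to H^1(D^\circ)$ is injective with image $\delta^*H^1(C)$, and it induces an isomorphism of rational mixed Hodge structures $H^2(F_E)\cong H^1(C)(-1)$.
\end{prop}

\begin{proof}
Let $E$ be regular. Since $P_E\setminus P^{(1)}$ has codimension at least $2$, we have $H^i(P^{(1)})=H^i(P_E)$ for $i\leq2$, and $H^3(P^{(1)})$ is of type $(2,2)$. The Gysin sequence is
\begin{multline*}
0\to H^1(F_E)\to H^0(D^\circ)(-1)\to H^2(P_E)\\
\to H^2(F_E)\xrightarrow{\Res}H^1(D^\circ)(-1)\to H^3(P^{(1)}).
\end{multline*}
By Proposition \ref{divisor}, the map from $H^0(D^\circ)$ is an isomorphism and $\delta^*$ is injective. Hence $H^1(F_E)=0$ and $\Res$ is injective. The subspace $\delta^*H^1(C)(-1)$ has weight $3$, so it maps to zero in $H^3(P^{(1)})$ and lies in the image of $\Res$.

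Now let $E$ be generic, and let $\gamma$ be in the image of $\Res$. Two successive residue maps in the coniveau spectral sequence of $P_E$ compose to zero \cite{BO}. Since $D$ is the only divisor outside $F_E$, this says that
$$\sum_{\Gamma'}\deg(\Gamma'/\Gamma)\,\mr{res}_{\Gamma'}\gamma=0$$
for each prime divisor $\Gamma$ of $D$, where $\Gamma'$ runs over the prime divisors above $\Gamma$ in the normalization. By Proposition \ref{branches}, $\gamma$ has no residue along any divisor of the normalization.

On a projective resolution $D'$ of the normalization, the residue divisor of $\gamma$ is therefore exceptional. It is also homologous to zero, by the Gysin sequence of $D'$. The classes of the exceptional divisors over a normal variety are linearly independent, so this divisor is zero and $\gamma$ extends to $D'$. Finally, $H^1(D')=\delta^*H^1(C)$, by Proposition \ref{divisor} and the birational invariance of $H^1$.
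\end{proof}

\section{Deformations of Elliptic Brackets and Algebras}

In this section, we combine \eqref{bulk} with the topology of the fibres to prove Theorem \ref{B}. We then pass to quadratic algebras.

\subsection{The Period Map}

A $d_\pi$-closed bivector $\beta$ on $X$ pulls back to a closed relative $2$-form on $\calF/S$. We write $\beta_E$ for its restriction to $F_E$.

\begin{prop}\label{detect}
We have $H^1_\pi(X)=0$. If $[\beta_E]=0$ in $H^2(F_E)$ for all generic $E$, then $[\beta]=0$ in $H^2_\pi(X)$.
\end{prop}

\begin{proof}
Let $q:\calF\to S$ be the projection, and let $\calK$ be the cone of $\calO_S\to Rq_*\Omega^\bullet_{\calF/S}$. Locally on $S$, it is represented by a bounded augmented \v Cech--de Rham complex of flat $\calO_S$-modules.

Let $\eta\in S$ be a scheme point of codimension $c$, with residue field $\kappa(\eta)$. Then $\calK\otimes^L\kappa(\eta)$ computes the reduced de Rham cohomology of $\calF_\eta$. Over a dense open subset of $\overline{\{\eta\}}$, relative de Rham cohomology is locally free of finite rank and commutes with base change \cite[III.5]{Har}. So this complex has the reduced Betti numbers of $F_E$, for $E$ general in $\overline{\{\eta\}}$. By Propositions \ref{codim}, \ref{smooth} and \ref{fibre}, its cohomology lies in the following degrees:
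\begin{itemize}
\item at least $2$ if $c\leq2$, since $E$ is regular;
\item at least $1$ if $c=3$, since $F_E$ is nonempty and connected;
\item at least $-1$ in all cases.
\end{itemize}

The local cohomology of $\calK$ at $\eta$ is $\calK_\eta\otimes^LH^c_\eta(\calO_S)[-c]$, and $H^c_\eta(\calO_S)$ is a union of modules of finite length. The bounds above are therefore raised by $c$. Thus every point with $c>0$ has local cohomology only in degrees at least $3$.

The coniveau spectral sequence now shows that $\HH^i(S,\calK)=0$ for $i\leq1$, and that $\HH^2(S,\calK)$ injects into $H^2_{\mr{dR}}(\calF_{\eta_0})$, where $\eta_0$ is the generic point. Hence $\HH^1(\calF,\Omega^\bullet_{\calF/S})=H^1(S,\calO_S)$, and the sequence
$$0\to H^2(S,\calO_S)\to\HH^2(\calF,\Omega^\bullet_{\calF/S})\to H^2_{\mr{dR}}(\calF_{\eta_0})$$
is exact. By generic base change, the hypothesis says that the class of $\beta$ maps to zero on the right. Being invariant, it then comes from $H^2(S,\calO_S)^G$. Both statements follow from \eqref{vanish} and \eqref{bulk}.
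\end{proof}

For generic $E$, Proposition \ref{fibre} lets us define $\lambda_\beta(E)\in H^1(C)$ by
$$\Res[\beta_E]=\delta^*\lambda_\beta(E).$$

\begin{prop}\label{period}
The class $\lambda_\beta(E)$ is independent of $E$, and $[\beta]\mapsto\lambda_\beta$ is an injective linear map $H^2_\pi(X)\to H^1(C)$.
\end{prop}

\begin{proof}
Let $E$ be regular. By Proposition \ref{divisor}, there are two loops in $D^\circ$ which map to a basis of $H_1(C,\Z)$. The tubes over them are compact $2$-cycles in $F_E$. They remain in $F_{E'}$ for $E'$ near $E$ in $S$, and the integrals of $\beta_{E'}$ over them are holomorphic in $E'$.

By Proposition \ref{smooth}, the divisors $D^\circ$ form a smooth family over the regular locus of $S$, and $\delta$ is a morphism on this family. Our cycles are thus homologous in $F_{E'}$ to tubes over loops with the same images in $H_1(C,\Z)$. For generic $E'$, the two integrals are $2\pi i$ times the coordinates of $\lambda_\beta(E')$. Hence $\lambda_\beta$ extends holomorphically to the regular locus. By Proposition \ref{codim} and Hartogs' theorem, it extends to a $G$-invariant holomorphic function on $S$.

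The polystable bundles $\bigoplus_{i=1}^rE_i$ with determinant $\det V$ form a family over a compact connected manifold isomorphic to $C^{r-1}$. This family lifts locally to $S$, so $\lambda_\beta$ is constant on polystable bundles. Every orbit closure in $S$ contains a polystable bundle, so $\lambda_\beta$ is constant. Injectivity is Proposition \ref{detect}.
\end{proof}

\subsection{Components of the Space of Poisson Structures}

It remains to show that the curve and the scale are independent moduli.

\begin{prop}\label{torelli}
The isomorphism class of $(X,\pi)$ determines $C$ up to isogeny. The subgroup of $\Aut(X)$ which preserves the line $\C\pi$ is finite.
\end{prop}

\begin{proof}
A general leaf $L$ is the quotient of $F_E$, for generic $E$, by a free torus action. We have $H^1(L)\subset H^1(F_E)=0$. The Leray spectral sequence then shows that $H^2(L)\to H^2(F_E)$ has kernel of type $(1,1)$ and cokernel of type $(2,2)$. By Proposition \ref{fibre}, $\mr{gr}^W_3H^2(L)\cong H^1(C)(-1)$ as rational Hodge structures. This proves the first statement.

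The subgroup in the second statement is algebraic. Suppose that it is infinite. There are no nonzero Poisson vector fields, because $H^1_\pi(X)=0$. Hence there is a unique vector field $\zeta$ on $X$ with $L_\zeta\pi=\pi$.

Translation by a point of $C[n]$ preserves $\det V$, so it preserves $V$ by (A2). Thus $C[n]$ acts on $(X,\pi)$, and it fixes $\zeta$ by uniqueness. This action comes from a representation on $H^0(V)$ of the central extension of $C[n]$ formed by the lifts of translations to $V$. The $k$-th power of its commutator pairing is the pairing of the theta group of $\det V$, which is non-degenerate. The commutator pairing is therefore non-degenerate, and the $n$-dimensional representation is irreducible. Schur's lemma gives $\zeta=0$, which is impossible since $\pi\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
For $\tau$ in the upper half plane $\mathfrak H$, let $C_\tau=\C/(\Z+\tau\Z)$. Let $V_\tau$ be the direct image of $\calO(n\cdot0)$ from $\C/(k\Z+\tau\Z)$. It is semistable of class $v$, hence stable. Trivializing the bundle $H^0(V_\tau)$ over $\mathfrak H$, we obtain a holomorphic family $\pi_\tau$ of brackets on $\PP^{n-1}$, and a holomorphic map
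$$\Theta:G\times\mathfrak H\times\C^*\to\Pois_n,\qquad(h,\tau,t)\mapsto t\,h_*\pi_\tau.$$
Translations act transitively on the stable bundles of class $v$, so the image consists of all brackets of type $(n,k)$. By Proposition \ref{torelli}, the fibres of $\Theta$ are countable, hence discrete. Thus $\Pois_n$ has dimension at least $n^2+1$ at every point $\pi$ of the image.

The Zariski tangent space to $\Pois_n$ at $\pi$ is the space of $d_\pi$-closed bivectors. By Propositions \ref{detect} and \ref{period}, its dimension is
$$(n^2-1)+\dim H^2_\pi(X)\leq n^2+1.$$
It follows that $\Pois_n$ is smooth of dimension $n^2+1$ at $\pi$, and that the map of Proposition \ref{period} is an isomorphism.

A holomorphic map with discrete fibres between manifolds of the same dimension is open. The image of $\Theta$ is therefore a connected open subset of the smooth locus of $\Pois_n$, which proves the remaining statements.
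\end{proof}

\begin{eg}
For $(n,k)=(3,1)$, the brackets are the smooth cubic forms on $\PP^2$, a family of dimension $10$. For $(n,k)=(4,1)$, they come from pencils of quadrics in $\PP^3$, and the cone over $\mr{Gr}(2,10)$ has dimension $17$. The first case without an open leaf beyond this one is $(n,k)=(6,1)$. Here $r=2$, the general leaves are fourfolds, and we obtain a component of dimension $37$ of the space of Poisson structures on $\PP^5$.
\end{eg}

\subsection{Components of the Space of Quadratic Algebras}

We regard $\calA_n$ as the locally closed subvariety of the Grassmannian of $\binom n2$-dimensional subspaces $R\subset\C^n\otimes\C^n$ on which $T(\C^n)/(R)$ has dimension $\binom{n+2}3$ in degree $3$. The polynomial ring is the point $o=\wedge^2\C^n$. The tangent space to the Grassmannian at $o$ is the space $\Hom(\wedge^2\C^n,\Sym^2\C^n)$ of quadratic bivector fields.

\begin{defn}\label{family}
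A family \emph{quantizing the brackets of type $(n,k)$} is a holomorphic map $(\tau,\hbar)\mapsto R(\tau,\hbar)\in\calA_n$, defined on a connected neighbourhood of a point $(\tau_0,0)\in\mathfrak H\times\C$, such that $R(\tau,0)=o$ and the bivector $\partial_\hbar R(\tau,0)$ induces on $\PP^{n-1}$ a bracket of type $(n,k)$ attached to $C_\tau$.
\end{defn}

\begin{proof}[Proof of Theorem \ref{Q}]
Let $\tilde\calA$ be the blow-up of $\calA_n$ at $o$. Each point of its exceptional divisor is the limiting direction of an arc in $\calA_n$. Along such an arc the algebras are flat in degrees at most $3$, so the leading term of the commutator satisfies the Jacobi identity. As a set, the exceptional divisor is therefore contained in the projectivized cone of quadratic Poisson structures.

Let $\varpi=\partial_\hbar R(\tau_0,0)$, and let $\pi$ be the bracket it induces. Projection to $\PP^{n-1}$ sends $d_\varpi$-closed quadratic bivectors to $d_\pi$-closed bivectors. An element of the kernel has the form $\epsilon\wedge\zeta$, where $\epsilon$ is the Euler field and $\zeta$ is a linear vector field with $\epsilon\wedge[\varpi,\zeta]=0$. Then $\zeta$ induces a Poisson vector field on $\PP^{n-1}$, so $\zeta\in\C\epsilon$ and the kernel is zero. By Theorem \ref{B}, the cone of quadratic Poisson structures has dimension at most $n^2+1$ at $\varpi$. Consequently $\tilde\calA$ has dimension at most $n^2+1$ at $[\varpi]$.

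Near $(1,\tau_0,0)$, the map $(h,\tau,\hbar)\mapsto h\cdot R(\tau,\hbar)$, with $h\in G$, lifts holomorphically to $\tilde\calA$. Its fibre over $[\varpi]$ lies in $\hbar=0$, and is countable by Proposition \ref{torelli}. Hence the Zariski closure of the image in $\calA_n$, which is irreducible, has dimension at least $n^2+1$. Any irreducible component containing it has strict transform passing through $[\varpi]$, and so has dimension at most $n^2+1$. The closure is thus a component.
\end{proof}

\begin{rmk}\label{elliptic}
The algebras $Q_{n,k}(C_\tau,\hbar)$ have the Hilbert series of the polynomial ring when $\hbar$ is not a torsion point \cite{CKS}. By semicontinuity, they lie in $\calA_n$ for all small $\hbar$. The identification of their semiclassical limit with the bracket on the space of extensions is due to Feigin and Odesskii \cite{FO98}; see \cite{HP18} for a detailed proof when $k=1$. With these two cited results, Theorem \ref{Q} says that for $1\leq k\leq n-2$ the elliptic algebras $Q_{n,k}$ are dense in an irreducible component of $\calA_n$. Neither result is used elsewhere in the paper.
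\end{rmk}

\appendix

\section{Sheaves on an Elliptic Curve}\label{app}

We record the standard facts used in the text. Torsion sheaves are regarded as semistable of slope $\infty$. For (A1)--(A3) see \cite{Ati} \cite{Tu}, and for (A4) see \cite{Sha} \cite{Nit} \cite{Sch}.

\begin{itemize}
\item[(A1)] We have $\Ext^1(A,A')=\Hom(A',A)^*$. If $A,A'$ are semistable and $\mu(A)<\mu(A')$, then both groups vanish, and $\dim\Hom(A,A')=\chi(A,A')>0$. In particular, Harder--Narasimhan filtrations split.

\item[(A2)] A semistable sheaf is stable exactly when its class is primitive. The stable sheaves of a primitive class $(\rho,d)$ have a fine moduli space, which the determinant identifies with $\Pic^d(C)$.

\item[(A3)] The semistable sheaves of a fixed slope form an abelian category, which is equivalent to the category of torsion sheaves by a Fourier--Mukai transform. The semistable bundles of class $(k+1,n)$ with fixed determinant have moduli space $\PP^{r-1}$, obtained as a good quotient. Its points are the polystable bundles.

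\item[(A4)] The stack of coherent sheaves of class $v$ is smooth of dimension $0$. The Harder--Narasimhan stratum of type $(w_1,\dots,w_j)$, with slopes decreasing, is smooth of codimension $\sum_{i<l}\chi(w_l,w_i)$. This number is twice the area enclosed by the polygon of the type, so the union of the strata of codimension at most $c$ is open. A family of constant type over a reduced base has a relative Harder--Narasimhan filtration. The stack of short exact sequences with subsheaf of class $v_1$ and quotient of class $v_2$ is smooth of dimension $-\chi(v_2,v_1)$.
\end{itemize}

Since $n\neq0$, the translations of $C$ act transitively on $\Pic^n(C)$. The statements of (A4) on smoothness and codimension therefore remain true after fixing the determinant, with all dimensions lowered by one.

\end{document}
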